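\documentclass[reqno,11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\er}{\mathrm e}
\newcommand{\ir}{\mathrm i}
\newcommand{\dr}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Sloping beaches and the inverse Steklov problem:\\ Triangles and convex polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
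\maketitle

\begin{abstract}
We prove that every set of mutually Steklov isospectral convex polygons is finite, and that every triangle is determined by its Steklov spectrum among all convex polygons. No genericity is assumed, and the number of vertices is not prescribed. The proofs use new spectral invariants, which are obtained by gluing solutions of sloping beach problems at the corners. In particular, we compute the determinant of the Dirichlet-to-Neumann operator of a convex polygon.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The inverse Steklov problem for polygons}
Let $P\subset\mathbb R^2$ be a convex polygon with consecutive side lengths $\ell=(\ell_1,\dots,\ell_n)$ and perimeter $L$. Let $\alpha_j\in(0,\pi)$ be the angle between the sides $j$ and $j+1$, with indices taken modulo $n$. The Steklov problem
\[
\Delta u=0\quad\text{in }P,\qquad \partial_nu=\sigma u\quad\text{on }\partial P,
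\]
where $\partial_n$ is the outward normal derivative, has eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\dots\nearrow\infty$. Two domains are \emph{isospectral} if these sequences coincide.

The Steklov spectrum does not determine a planar domain: Hu, Shi and Tang \cite{HST} recently found non-congruent isospectral strictly convex domains. Positive results therefore concern restricted classes, see the surveys \cite{GP,CGGS}. For example, a rectangle is determined among rectangles \cite{GLPS}.

The theory for general polygons goes back to Levitin, Parnovski, Polterovich and Sher \cite{LPPS1}. They obtained sharp asymptotics of sloshing eigenvalues by gluing solutions of the sloping beach problem at the two ends of the free surface. In \cite{LPPS2} they showed that the Steklov eigenvalues of a polygon are asymptotic to the roots of a trigonometric polynomial. Set
\begin{equation}\label{eq:Q}
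c_j=\cos\frac{\pi^2}{2\alpha_j},\qquad
Q_P(\sigma)=\sum_{\zeta\in\{\pm1\}^n}p_\zeta\,\er^{\ir\sigma\ell\cdot\zeta},\qquad
p_\zeta=\prod_{j:\ \zeta_j\ne\zeta_{j+1}}c_j .
\end{equation}
We will use the following result.

\begin{theorem}[Krymski, Levitin, Parnovski, Polterovich and Sher \cite{KLPPS}]\label{thm:KLPPS}
The \emph{characteristic polynomial} $\frac12Q_P(\sigma)-\prod_j\sin(\pi^2/2\alpha_j)$ is determined by the Steklov spectrum of $P$.
\end{theorem}

In \cite{KLPPS} this was used to recover the side lengths under genericity assumptions on the lengths and the angles. Dryden, Gordon, Moreno, Rowlett and Villegas-Blas proved that \emph{almost every} convex polygon is determined up to finitely many possibilities \cite{DGMRV1}, and that \emph{almost every} triangle is determined among triangles \cite{DGMRV2}.

The characteristic polynomial cannot remove the word ``almost''. Call an angle \emph{odd} if it is one of $\pi/3,\pi/5,\pi/7,\dots$. These are exactly the angles with $c_j=0$, and $Q_P$ does not see them. For instance, all parallelograms with an angle $\pi/3$ and a given perimeter have the same characteristic polynomial. So do two triangles of equal perimeter with angles $(\frac\pi3,\frac\pi{15},\frac{3\pi}5)$ and $(\frac\pi5,\frac\pi5,\frac{3\pi}5)$.

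\subsection{Spectral finiteness and spectral determination}
Our main results settle both questions without exceptions.

\begin{theorem}\label{thm:finite}
For every convex polygon $P$ there are, up to congruence, only finitely many convex polygons isospectral to $P$.
\end{theorem}

\begin{theorem}\label{thm:triangle}
A convex polygon isospectral to a triangle is congruent to that triangle.
\end{theorem}

In both theorems the competing polygons may have any number of vertices. For the Laplacian, triangles are determined among triangles by a theorem of Durso \cite{Du}, see also \cite{GM}. Our method also gives the following.

\begin{proposition}\label{prop:regular}
Every regular polygon and every rectangle is determined by its Steklov spectrum among all convex polygons. Every parallelogram is determined among parallelograms.
\end{proposition}

\begin{remark}
We do not know whether every convex polygon is determined uniquely, and we make no claim about non-convex polygons.
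\end{remark}

\subsection{Asymptotics of the Steklov determinant}
The new invariants come from the entire function
\begin{equation}\label{eq:D}
D(\lambda)=\lambda L\prod_{k\ge1}\Big(1+\frac\lambda{\sigma_k}\Big)\er^{-\lambda/\sigma_k}.
\end{equation}
It is determined by the spectrum, since $L$ is the top frequency of $Q_P$. To describe it for large $\lambda$ we need two definitions. For $0<a\le1$ let
\begin{equation}\label{eq:Phi}
I(a)=\int_0^\infty\frac{\tanh^2(x/a)}{\sinh^2x}\dr x,\qquad
\Phi(a)=\frac14\int_a^1\frac{I(b)-1}{b}\dr b .
\end{equation}
The function $I$ is strictly decreasing and $I(1)=1$. Hence $\Phi$ is strictly decreasing and strictly convex, $\Phi(1)=0$, and $\Phi(a)\to\infty$ as $a\to0$.

\begin{definition}\label{def:g}
Let $\mu_j=\pi/\alpha_j$. Place the $j$th vertex at $0\in\mathbb C$, with the adjacent sides along $\arg z=0$ and $\arg z=\alpha_j$. If $f$ maps the upper half-plane conformally onto $P$ and $f(0)=0$, then $f^{\mu_j}$ is analytic at $0$ by reflection. There is exactly one such $f$ with
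\[
f(w)^{\mu_j}=w+g_jw^3+O(w^4).
\]
This defines a real number $g_j=g_j(P)$.
\end{definition}

We show in Lemma \ref{lem:g} that $g_j>0$. Let $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$, and let $\sum'$ denote summation over those $j$ with $\mu_j\notin\N$. Consider numbers of the form
\begin{equation}\label{eq:nu}
\nu=m_0+2{\sum}'m_j\mu_j,\qquad m_0,m_j\in\N_0,\qquad {\sum}'m_j\ge1 .
\end{equation}
We call $\nu$ \emph{composite} if it has such a representation with $m_0+\sum'm_j\ge2$.

\begin{theorem}\label{thm:det}
Let $P$ be a convex polygon. There is a constant $b$ such that, as $\lambda\to+\infty$,
\begin{equation}\label{eq:det}
\log D(\lambda)=-\frac L\pi\lambda\log\lambda+b\lambda+\sum_{j=1}^n\Phi\Big(\frac{\alpha_j}\pi\Big)+\mathcal R(\lambda),\qquad \mathcal R(\lambda)=o(1).
\end{equation}
The remainder has a complete asymptotic expansion
\begin{equation}\label{eq:rem}
\mathcal R(\lambda)\sim{\sum}'g_j\,e_{\mu_j}(\lambda)+\sum_{m\ge1}b_m\lambda^{-m}+\sum_{\nu\ \mathrm{composite}}\lambda^{-\nu}q_\nu(\log\lambda)
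\end{equation}
with constants $b_m$ and polynomials $q_\nu$. Here $e_\mu(\lambda)=B_\mu\lambda^{-2\mu}$ if $2\mu\notin\N$, and $e_\mu(\lambda)=B_\mu\lambda^{-2\mu}\log\lambda$ if $2\mu$ is an odd integer. The constant $B_\mu$ is non-zero and depends only on $\mu$.
\end{theorem}

\begin{corollary}\label{cor:inv}
The spectrum of a convex polygon determines $L$ and $\Phi_P:=\sum_j\Phi(\alpha_j/\pi)$. It determines whether all $\mu_j$ are integers. If they are not, it determines
\[
\mu_*=\min\{\mu_j:\mu_j\notin\N\}\qquad\text{and}\qquad g_*=\sum_{j:\ \mu_j=\mu_*}g_j .
\]
In particular, it determines whether there is an obtuse angle and, if so, the largest angle.
\end{corollary}

\begin{proof}
If all $\mu_j$ are integers, \eqref{eq:rem} contains only integer powers of $\lambda$. Otherwise, since composite exponents exceed $2\mu_*$ and $g_*>0$, the first term which is not an integer power is $g_*e_{\mu_*}(\lambda)$. Obtuse angles correspond to $1<\mu_j<2$.
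\end{proof}

\begin{remark}
The constant term in \eqref{eq:det} says that the regularised product of the non-zero eigenvalues is $L\exp(-\Phi_P)$. For smooth simply connected domains this product equals $L$, by Edward and Wu \cite{EW}. See \cite{JW} for a recent application of the Steklov determinant to isospectral compactness.
\end{remark}

\subsection{Outline of the approach}
We take from \cite{LPPS1} the idea of gluing exact solutions of the sloping beach problem at the corners. The solutions used there, due to Peters \cite{Pe}, consist of a plane wave and an algebraically decaying tail. The tail is absent for certain special angles. The plane waves produce the characteristic polynomial, while the tails are treated as errors.

Here the tails carry the information. We take the spectral parameter $\sigma=-\lambda$ large and negative. Then there are no plane waves, and the maximum principle replaces the completeness argument of \cite{LPPS1}. The tail emitted by a corner is reflected by the rest of the polygon and returns to the same corner. This produces the term $g_je_{\mu_j}$, which cannot vanish because a convex polygon lies strictly inside each of its sectors. The iteration which glues the model solutions follows the usual pattern of compound asymptotic expansions, cf.\ \cite{CD,MNP}.

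To find the constant term we open all the angles gradually to $\pi$ and differentiate the determinant. This is a variation of Polyakov--Alvarez type, cf.\ \cite{OPS,AR} for the Laplacian. The inverse results then follow from two convexity properties: $\Phi$ is strictly convex in the angle, and $g_j$ is strictly convex in the side lengths.

\subsection{Plan of the paper}
In Section \ref{sec:glue} we describe the model solutions and glue them. Theorem \ref{thm:det} is proved in Section \ref{sec:det} and Theorem \ref{thm:finite} in Section \ref{sec:finite}. Section \ref{sec:tri} contains the proofs of Theorem \ref{thm:triangle} and Proposition \ref{prop:regular}. The model solutions are constructed in Appendix \ref{app:model}. Appendix \ref{app:square} checks \eqref{eq:det} on the square.

\section{Gluing of sloping beach solutions}\label{sec:glue}

\subsection{Green's functions}
Let $\Omega$ be a convex polygon, a convex sector or a half-plane, and let $\lambda\ge1$. Consider the problem
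\begin{equation}\label{eq:robin}
-\Delta u=f\quad\text{in }\Omega,\qquad u+\lambda^{-1}\partial_nu=\eta\quad\text{on }\partial\Omega .
\end{equation}
Solutions are understood weakly, with $\nabla u\in L^2(\Omega)$ and $u|_{\partial\Omega}\in L^2(\partial\Omega)$. We write $G^\Omega_\lambda$ for the Green's function and for the operator $f\mapsto u$ when $\eta=0$. The Dirichlet Green's function is denoted by $G_\infty^\Omega$.

If $f$ is supported in a compact set $E\subset\overline\Omega$ containing no vertex, then
\begin{equation}\label{eq:max}
\|u\|_\infty\le C_E\|f\|_\infty+\|\eta\|_\infty .
\end{equation}
For $f=0$ this is the maximum principle, obtained by testing with $(\pm u-\|\eta\|_\infty)_+$. The general case follows by subtracting $G^\Omega_\infty f$, whose gradient is bounded because no angle exceeds $\pi$.

For the half-plane $H=\{x_2>0\}$ the Fourier transform gives
\begin{equation}\label{eq:half}
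G^H_\lambda(x,y)=G^H_\infty(x,y)+\frac1\pi\Re\int_0^\infty\frac{\er^{-\lambda t}\dr t}{t+x_2+y_2+\ir(x_1-y_1)} .
\end{equation}
By Watson's lemma, $G^H_\lambda$ has an expansion in powers of $\lambda^{-1}$, with all derivatives, on compact subsets of $\overline H\times\overline H$ off the diagonal. The expansion starts with $\lambda^{-1}$ if $y\in\partial H$. For $x,y\in\partial H$ and $y\to x$ we have $G^H_\lambda(x,y)=-\frac1\pi\log(\lambda|x-y|)+\mathrm{const}+o(1)$.

Suppose that $\Omega$ and $\Omega'$ coincide near the support of a smooth cut-off function $\psi$. Suppose also that $\partial_n\psi=0$, that $\nabla\psi=0$ near the vertices, and that $\psi=1$ near $y$. Then
\begin{equation}\label{eq:loc}
G^\Omega_\lambda(\cdot,y)=\psi\,G^{\Omega'}_\lambda(\cdot,y)+G^\Omega_\lambda\big([\Delta,\psi]G^{\Omega'}_\lambda(\cdot,y)\big).
\end{equation}
Finally, for $x$ on an open side of $\Omega$, let $H\supset\Omega$ be the half-plane bounded by that side, and set
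\begin{equation}\label{eq:kappa}
\kappa_\lambda(x)=\lim_{y\to x}\big(G_\lambda^\Omega-G^H_\lambda\big)(x,y).
\end{equation}

\subsection{The sloping beach problem}
Let $\M$ be the set consisting of the functions $\lambda^{-m}$, $m\in\N_0$, and $\lambda^{-\nu}(\log\lambda)^p$, with $\nu$ as in \eqref{eq:nu} and $p\in\N_0$. It is closed under multiplication. A function \emph{has an expansion in} $\M$ if, for every $N$, it equals a finite linear combination of elements of $\M$ plus $O(\lambda^{-N})$. For a sector, \eqref{eq:nu} involves only its own angle.

Let $S=\{|\theta|<\alpha/2\}$ in polar coordinates $(r,\theta)$, and let $\mu=\pi/\alpha$. The harmonic functions
\[
u_k=r^{k\mu}\sin\big(k\mu(\tfrac\alpha2-\theta)\big),\qquad k\in\N,
\]
vanish on $\partial S$. They are even in $\theta$ for odd $k$, and odd for even $k$. The model problem is
\begin{equation}\label{eq:beach}
\Delta U=0\quad\text{in }S,\qquad \partial_nU+U=0\quad\text{on }\partial S .
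\end{equation}
Up to the sign in the boundary condition, its even and odd parts are the Robin--Neumann and Robin--Dirichlet sloping beach problems of \cite{LPPS1} with angle $\alpha/2$. By scaling and symmetry, the function \eqref{eq:kappa} for the sector has the form $\kappa_\lambda=\frac12h_\alpha(\lambda r)$.

\begin{theorem}\label{thm:model}
Let $0<\alpha<\pi$.
\begin{enumerate}
\item[\rm(i)] For each $k\in\N$, problem \eqref{eq:beach} has a solution $U_k$ with the same parity as $u_k$, which is bounded and has finite Dirichlet integral near the vertex. As $r\to\infty$, the function $r^{-k\mu}(U_k-u_k)$ has an expansion in $\M\setminus\{1\}$ with respect to $r$. Its coefficients are smooth in $\theta$, and it can be differentiated. If $\mu\in\N$, then $U_k$ is a polynomial.
\item[\rm(ii)] Let $\mu\notin\N$. There is $B_\mu\ne0$ such that the part of order $R^0$ in the expansion of $\int_{\partial S\cap\{r<R\}}U_1^2\dr s$ as $R\to\infty$ equals $2\pi\mu B_\mu$ if $2\mu\notin\N$, and $2\pi\mu B_\mu\log R+\mathrm{const}$ if $2\mu$ is odd.
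\item[\rm(iii)] We have $|h_\alpha(r)|\le C\min(r^{-1/2},r^{-3/2})$, uniformly for $\alpha$ in compact subsets of $(0,\pi]$. With $a=\alpha/\pi$,
\[
\int_0^\infty h_\alpha(r)\dr r=0,\qquad \int_0^\infty h_\alpha(r)\log r\dr r=-\frac{I(a)-1}4=a\,\Phi'(a).
\]
\end{enumerate}
\end{theorem}

The proof is given in Appendix \ref{app:model}. Put $U_{k,\lambda}(x)=\lambda^{-k\mu}U_k(\lambda x)$. These functions satisfy the homogeneous version of \eqref{eq:robin}, and they are bounded on bounded sets uniformly in $\lambda\ge1$. On compact sets away from the vertex, $U_{k,\lambda}-u_k$ has an expansion in $\M\setminus\{1\}$.

On $\partial S$ we have $U_k=-\partial_nU_k$. Hence, for every $N$ and for bounded $r>0$,
\begin{equation}\label{eq:Ubdry}
U_{k,\lambda}\big|_{\theta=\alpha/2}=\lambda^{-1}r^{k\mu-1}\sum_{\m\in\M}d_{k\m}\,\m(\lambda r)+O\big((\lambda r)^{-N}\big),
\end{equation}
where the finite sum runs over elements of $\M$ with exponent at most $N-1$. For $\lambda r\ge1$ this is part (i). For $\lambda r\le1$ every term in \eqref{eq:Ubdry} is itself $O((\lambda r)^{-N})$.

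\subsection{The gluing lemma}
Let $\Omega$ be the polygon $P$ or a sector. Attach to the $j$th vertex the functions $u_{jk}$ and $U_{jk,\lambda}$ defined above. Let $\varphi_j$ be a radial cut-off function with small support, equal to one near that vertex. Let $r$ denote the distance to the nearest vertex.

\begin{lemma}\label{lem:glue}
Let $N\in\N$, and let $f\in C^\infty(\overline\Omega)$ be supported in a fixed compact set containing no vertex. Then, uniformly on $\partial\Omega$,
\begin{equation}\label{eq:glue}
G_\lambda^\Omega f=\sum_{\m\in\M}\m(\lambda)\Big(\lambda^{-1}v_\m+\sum_{j,k}d_{\m jk}\,\varphi_jU_{jk,\lambda}\Big)+O(\lambda^{-N}).
\end{equation}
The sums are finite, the $d_{\m jk}$ are constants, and the $v_\m$ are continuous functions on $\partial\Omega$, independent of $\lambda$, with $v_\m=O(r^N)$. All terms depend linearly on $f$, and all bounds are controlled by a $C^m$ norm of $f$, with $m=m(N)$. For $\m=1$, the number $d_{1j1}$ is the coefficient of $u_{j1}$ in the expansion of $G^\Omega_\infty f$ at the $j$th vertex.
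\end{lemma}

\begin{proof}
Let $\mathcal C^s$ be the space of functions on $\overline\Omega$, or on $\partial\Omega$, which are smooth off the vertices and whose derivatives of order $i$ are $O(r^{s-i})$ near the vertices, for all $i$. For a sector we also require them to be $O(r^{-3/4-i})$ at infinity. We use the following standard fact \cite{Ko}. If $f$ is as above and $\eta\in\mathcal C^s$, $s>2$, then the bounded solution of $-\Delta u^0=f$, $u^0|_{\partial\Omega}=\eta$ has the form
\[
u^0=v+\sum_{k\mu_j<s}d_{jk}\varphi_ju_{jk},\qquad v\in\mathcal C^{s-1},
\]
with $v$ and $d_{jk}$ depending linearly and continuously on $(f,\eta)$. Note that $v=\eta$ on $\partial\Omega$.

Replace each $u_{jk}$ by the corresponding model solution:
\[
\tilde u=v+\sum d_{jk}\varphi_jU_{jk,\lambda}.
\]
If $u$ solves \eqref{eq:robin} with data $(f,\eta)$, then $u-\tilde u$ solves it with data
\[
f'=\sum d_{jk}[\Delta,\varphi_j](U_{jk,\lambda}-u_{jk}),\qquad \eta'=-\lambda^{-1}\partial_nv .
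\]
Here $f'$ is supported away from the vertices and has an expansion in $\M\setminus\{1\}$ with smooth coefficients, while $\partial_nv\in\mathcal C^{s-2}$.

We start with $\eta=0$ and $s=3N+4$, and apply the same step to $\partial_n v$ and to each coefficient of $f'$. Every step gains at least one power of $\lambda^{-1}$. After $N+1$ steps the remaining data are $O(\lambda^{-N})$, and \eqref{eq:max} applies. The boundary values of the functions $v$ are the successive data $\eta$, and these always come with a factor from $\lambda^{-1}\M$. This gives \eqref{eq:glue}. The element $\m=1$ multiplies $U_{jk,\lambda}$ only at the first step, which proves the last assertion.
\end{proof}

\section{Asymptotics of the determinant}\label{sec:det}

\subsection{A variational formula}
Let $\rho\in L^p$, $p>1$, be a weight on the unit circle which is bounded below by a positive constant. Let $\Lambda$ be the Dirichlet-to-Neumann operator of the unit disk. Define $D(\lambda,\rho)$ by \eqref{eq:D}, using the eigenvalues of $\Lambda u=\sigma\rho u$ and $L=\int\rho\dr x$. If $F$ maps the disk conformally onto $P$, then $D(\lambda)=D(\lambda,|F'|)$.

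Let $\Pi$ be the orthogonal projection onto constants and let $T=\Lambda+\Pi$. The kernel of $T^{-1}$ is $-\frac1\pi\log|x-y|+\frac1{2\pi}$. Hence $K_\rho=T^{-1/2}\rho T^{-1/2}$ has Hilbert--Schmidt norm at most $C\|\rho\|_{L^p}$. Set
\[
X=\lambda K_\rho-\Pi,\qquad\text{so that}\qquad 1+X=T^{-1/2}(\Lambda+\lambda\rho)T^{-1/2}.
\]
The regularised determinant satisfies $\partial_\lambda^2\log\det_2(1+X)=-\sum_{k\ge0}(\sigma_k+\lambda)^{-2}$. As $\lambda\to0$, the lowest eigenvalue of $1+X$ is $\lambda L/2\pi+O(\lambda^2)$, so $\det_2(1+X)\sim\er\lambda L/2\pi$. Therefore
\begin{equation}\label{eq:det2}
{\det}_2(1+X)=\frac{\er}{2\pi}\,\er^{c(\rho)\lambda}D(\lambda,\rho)
\end{equation}
for some constant $c(\rho)$.

Let $G$ be the Green's function of the disk with boundary condition $\partial_nu+\lambda\rho u=0$. On the circle it is the kernel of $(\Lambda+\lambda\rho)^{-1}$. It is positive, and it is bounded above by the Green's function for a constant weight. The symmetric operator $G-T^{-1}=-G(\lambda\rho-\Pi)T^{-1}$ therefore has a continuous kernel. It also equals $T^{-1/2}((1+X)^{-1}-1)T^{-1/2}$, so it is of trace class. Hence, for any variation of $\lambda\rho$ in $L^p$,
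\begin{equation}\label{eq:var}
\delta\log{\det}_2(1+X)=\Tr\big(((1+X)^{-1}-1)\,\delta X\big)=\int (G-T^{-1})(x,x)\,\delta(\lambda\rho)\dr x .
\end{equation}

\subsection{The constant term}
Let $a_j=\alpha_j/\pi$. By the Schwarz--Christoffel formula, $\rho=|F'|=\mathrm{const}\cdot\prod_j|z-z_j|^{a_j-1}$, where the $z_j$ are the prevertices. The weights $\rho_t=\rho^t$, $0\le t\le1$, are uniformly bounded below and form a $C^1$ curve in $L^p$ for some $p>1$.

Near the unit circle consider the flat metric $|z|^{t-1}|F'(z)|^t|\mathrm dz|$, whose length element on the circle is $\mathrm ds=\rho_t\,\mathrm dx$. The geodesic curvature of the arcs between the points $z_j$ is proportional to $t(1+\partial_n\log|F'|)=0$. So, near its boundary, the disk with this metric is locally isometric to a half-plane or to a sector of angle $\pi a_j(t)$, where
\[
a_j(t)=1+t(a_j-1).
\]
The size of these neighbourhoods is uniform in $t$. Green's functions are conformally invariant, so $\kappa_\lambda$ is defined by \eqref{eq:kappa} in the flat coordinates. Comparing the logarithmic singularities, we get
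\begin{equation}\label{eq:diag}
(G-T^{-1})(x,x)=-\frac1\pi\log\big(\lambda\rho_t(x)\big)+c_0+\kappa_\lambda(x),
\end{equation}
where $c_0$ is an absolute constant.

\begin{lemma}\label{lem:local}
Uniformly in $t\in[0,1]$, we have $\kappa_\lambda=\frac12h_{\pi a_j(t)}(\lambda r)+O(\lambda^{-2})$ near $z_j$, where $r$ is the flat distance to $z_j$. Away from the points $z_j$ we have $\kappa_\lambda=O(\lambda^{-2})$.
\end{lemma}

\begin{proof}
Let $S$ be a sector of angle $\alpha\le\pi$, and fix $R>0$. Suppose that $u$ is harmonic in $S\cap\{r<R\}$, satisfies $u+\lambda^{-1}\partial_nu=0$ on $\partial S$, and $|u|\le1$ for $r=R$. We claim that $|u|\le C/\lambda$ on $\partial S\cap\{r\le R/2\}$.

Map $S$ onto a half-plane by the power $\mu\ge1$, and pull back the Poisson integral of a suitable smooth non-negative function. This gives a harmonic function $v\ge0$ with bounded gradient in $S\cap\{r<R\}$, such that $v\ge1$ for $r=R$ and $v=0$ on $\partial S\cap\{r\le R/2\}$. Then $v+\lambda^{-1}\|\nabla v\|_\infty$ is a supersolution, and the claim follows.

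Now take a neighbourhood $\{r<4\delta\}$ of $z_j$ and let $W=G-G_\lambda^S$. It solves the homogeneous problem there in each variable. For $r(x)=2\delta$ and $r(y)=3\delta$ both Green's functions are bounded uniformly in $t$ and $\lambda\ge1$: the first by comparison with a constant weight, the second by \eqref{eq:max}--\eqref{eq:loc}. Applying the claim in $x$ and then in $y$ gives $W=O(\lambda^{-2})$ for boundary points with $r\le\delta$. At other boundary points use the same argument with $\alpha=\pi$.
\end{proof}

By \eqref{eq:var} and \eqref{eq:diag}, with $L_t=\int\rho_t\dr x$,
\[
\partial_t\log{\det}_2(1+X)=-\frac{\partial_tL_t}\pi\lambda\log\lambda+c_1(t)\lambda+\lambda\int\kappa_\lambda\log\rho\dr s ,
\]
where $c_1(t)$ does not depend on $\lambda$. Near $z_j$ we have
\[
\log\rho=\frac{a_j-1}{a_j(t)}\log r+c_{2,j}(t)+O(r).
\]
By Lemma \ref{lem:local} and Theorem \ref{thm:model}(iii), uniformly in $t$,
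\[
\lim_{\lambda\to\infty}\lambda\int\kappa_\lambda\log\rho\dr s=\sum_j(a_j-1)\Phi'(a_j(t))=\partial_t\sum_j\Phi(a_j(t)).
\]
For $t=0$ the non-zero eigenvalues are $1,1,2,2,\dots$. With Euler's constant $\gamma$, Stirling's formula gives
\[
\log D(\lambda,1)=\log\frac{2\pi\lambda\,\er^{-2\gamma\lambda}}{\Gamma(1+\lambda)^2}=-2\lambda\log\lambda+(2-2\gamma)\lambda+o(1).
\]
Integrating over $t\in[0,1]$ and using \eqref{eq:det2}, we obtain \eqref{eq:det}.

\subsection{Expansion of the remainder}
From now on $t=1$, and we work in $P$. Varying $\lambda$ in \eqref{eq:var} shows that $\mathcal R'(\lambda)$ differs from $\int_{\partial P}\kappa_\lambda\dr s$ by a constant. Both $\mathcal R$ and this integral tend to zero, so
\begin{equation}\label{eq:Rprime}
\mathcal R'(\lambda)=\int_{\partial P}\kappa_\lambda\dr s .
\end{equation}
Let $\chi_j$ be radial cut-off functions equal to one near the vertices, with $\varphi_j=1$ near $\operatorname{supp}\chi_j$.

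\smallskip
\noindent\emph{Step 1: away from the vertices.} By \eqref{eq:loc},
\[
\kappa_\lambda(x)=G^P_\lambda\big([\Delta,\psi]G^H_\lambda(\cdot,x)\big)(x)
\]
for a cut-off function $\psi$ supported near $x$. The source is smooth, and by \eqref{eq:half} it has an expansion in $\lambda^{-1},\lambda^{-2},\dots$. By Lemma \ref{lem:glue} and \eqref{eq:Ubdry}, $\kappa_\lambda$ has an expansion in $\lambda^{-2}\M$, uniformly on compact subsets of the open sides.

The same argument in a sector shows that $h_{\alpha_j}(\lambda)$ has an expansion in $\lambda^{-2}\M$. Since $\int_0^\infty h_{\alpha_j}\dr r=0$, so does
\[
\int_0^\infty\chi_j(r)h_{\alpha_j}(\lambda r)\dr r=-\int_0^\infty(1-\chi_j(r))h_{\alpha_j}(\lambda r)\dr r .
\]
Thus, up to an expansion in $\lambda^{-2}\M$, the integral \eqref{eq:Rprime} equals
\[
\sum_j\int_{\partial P}\chi_j(x)W_j(x,x)\dr s,\qquad W_j=G^P_\lambda-G_\lambda^{S_j},
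\]
where $S_j$ is the sector at the $j$th vertex. We fix $j$ and drop it from the notation.

\smallskip
\noindent\emph{Step 2: the structure of $W$.} Let $x,y\in\partial P\cap\operatorname{supp}\chi$. By \eqref{eq:loc},
\[
W(x,y)=(G^P_\lambda f_y)(x),\qquad f_y=[\Delta,\varphi]G^S_\lambda(\cdot,y).
\]
For $z$ near $\operatorname{supp}\nabla\varphi$, symmetry and \eqref{eq:loc} give
\[
G^S_\lambda(z,y)=G^S_\lambda\big([\Delta,\psi]G^H_\lambda(\cdot,z)\big)(y).
\]
Here $\psi$ is supported near $z$ and can be chosen locally independent of $z$. This source is smooth in $z$ and has an expansion in powers of $\lambda^{-1}$. Applying Lemma \ref{lem:glue} in $S$ to the source and its $z$-derivatives, we expand $f_y$ in the form \eqref{eq:glue} with respect to $y$, in any $C^m$ norm with respect to $z$. Next we apply Lemma \ref{lem:glue} in $P$ to each coefficient, and \eqref{eq:max} to the remainder. On the diagonal this gives
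\begin{equation}\label{eq:W}
W(x,x)=\sum_{\m}\m(\lambda)\Big(\sum_{k,l}d_{\m kl}U_{k,\lambda}U_{l,\lambda}+\lambda^{-1}\sum_kv_{\m k}U_{k,\lambda}+\lambda^{-2}v_\m\Big)(x)+O(\lambda^{-N}).
\end{equation}
The sums are finite, the $v_\m$ are bounded, and $v_{\m k}=O(r^N)$.

The number $d_{111}$ is the coefficient of $u_1(x)u_1(y)$ in $G^P_\infty-G^S_\infty$. To compute it, let $\phi(w)=f(w)^\mu=w+gw^3+\dots$ be as in Definition \ref{def:g}, and write $x=f(w)$, $y=f(w')$. Then
\[
(G^P_\infty-G^S_\infty)(x,y)=\frac1{2\pi}\log\left|\frac{\phi(w)-\phi(w')}{w-w'}\cdot\frac{w-\overline{w'}}{\phi(w)-\overline{\phi(w')}}\right|=-\frac g\pi\Im w\,\Im w'+\dots,
\]
where the omitted terms have degree at least three. Since $u_1(x)=\Im\phi(w)$, we get $d_{111}=-g/\pi$.

\smallskip
\noindent\emph{Step 3: integration.} Multiply \eqref{eq:W} by $\chi$ and integrate. By \eqref{eq:Ubdry}, the terms containing $v_{\m k}$ or $v_\m$ contribute elements of $\lambda^{-2}\M$, up to $O(\lambda^{-N})$. If $\mu\in\N$, the same holds for the remaining terms, because then $U_{k,\lambda}|_{\partial S}$ is a polynomial in $\lambda^{-1}$ without constant term.

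Let $\mu\notin\N$, and let $J_{kl}(R)=\int_{\partial S\cap\{r<R\}}U_kU_l\dr s$. Then
\[
\int_{\partial S}\chi\, U_{k,\lambda}U_{l,\lambda}\dr s=-\lambda^{-(k+l)\mu-1}\int_0^\infty\chi'(R)J_{kl}(\lambda R)\dr R .
\]
By parity, $J_{kl}=0$ if $k+l$ is odd. Otherwise, by \eqref{eq:Ubdry}, the expansion of $J_{kl}(R)$ consists of a polynomial in $\log R$ and of terms $R^{(k+l)\mu-1}\m(R)$, $\m\in\M$. The latter again contribute elements of $\lambda^{-2}\M$. The polynomial contributes terms
\[
\lambda^{-1}\lambda^{-(k+l)\mu}(\log\lambda)^p\,\m(\lambda)
\]
to $\mathcal R'$, with $\m$ from \eqref{eq:W}. Unless $k=l=1$ and $\m=1$, such a term has the form $\lambda^{-1-\nu}(\log\lambda)^{p'}$ with $\nu$ composite. Every element of $\lambda^{-2}\M$ either has this form or is an integer power of $\lambda$.

By Theorem \ref{thm:model}(ii) and $d_{111}=-g/\pi$, the case $k=l=1$, $\m=1$ contributes $-2\mu g\lambda^{-1}e_\mu(\lambda)$, plus an integer power if $2\mu$ is odd. Integrating the resulting expansion of $\mathcal R'$ from $\lambda$ to $\infty$ gives \eqref{eq:rem}. This completes the proof of Theorem \ref{thm:det}. \qed

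\section{Finiteness of isospectral sets}\label{sec:finite}

\subsection{Positivity and convexity of $g_j$}
Fix the sequence of angles, and hence the unit tangent vectors $\mathbf t_1,\dots,\mathbf t_n$ of the sides. The polygons with these angles are parametrised by the convex cone
\[
\Big\{\ell\in(0,\infty)^n:\ \sum_i\ell_i\mathbf t_i=0\Big\}.
\]

\begin{lemma}\label{lem:g}
Each $g_j$ is positive and strictly convex on this cone.
\end{lemma}

\begin{proof}
We use an elementary case of the boundary Schwarz lemma of Burns and Krantz \cite{BK}. Let $\phi$ be a holomorphic self-map of the upper half-plane which is analytic near $0$, real on the real axis there, and satisfies $\phi(w)=w+\beta w^3+O(w^4)$. Then either $\beta>0$ or $\phi(w)\equiv w$.

Indeed, $-1/\phi$ has positive imaginary part, and $-1/w$ is the contribution of the atom at $0$ to its Herglotz representation. So $1/w-1/\phi=\beta w+O(w^2)$ has non-negative imaginary part. Hence either $\beta>0$ or this function vanishes identically.

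Since $P$ is a bounded subset of its sector, $\phi=f^{\mu_j}$ is such a map and is not the identity. Thus $g_j>0$.

Let $P_0,P_1$ be two polygons in the cone, placed as in Definition \ref{def:g}, and let $0<t<1$. The convex combination of their length vectors corresponds to the Minkowski combination $P_t=(1-t)P_0+tP_1$. Let $f_0,f_1,f_t$ be the normalised conformal maps. The function $\tilde f=(1-t)f_0+tf_1$ takes values in $P_t$, and
\[
f_t^{-1}(\tilde f(w))=w+\big((1-t)g_j(P_0)+tg_j(P_1)-g_j(P_t)\big)w^3+O(w^4).
\]
So the convexity inequality is strict unless $f_t=\tilde f$.

Suppose that $f_t=\tilde f$. A vertex of $P_t$ can be written as $(1-t)x_0+tx_1$ with $x_i\in\overline{P_i}$ only if $x_0$ and $x_1$ are the corresponding vertices. Hence $f_0$ and $f_1$ have the same prevertices. By the Schwarz--Christoffel formula and the normalisation, $f_0=f_1$, so $P_0=P_1$.
\end{proof}

\subsection{Lengths from the characteristic polynomial}
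The next lemma allows arbitrary rational relations between the lengths.

\begin{lemma}\label{lem:lengths}
Fix non-zero real numbers $c_1,\dots,c_m$, and define $p_\zeta$, $\zeta\in\{\pm1\}^m$, as in \eqref{eq:Q}. For any function $Q$ there are only finitely many $\ell\in(0,\infty)^m$ such that $\sum_\zeta p_\zeta\er^{\ir\sigma\ell\cdot\zeta}\equiv Q(\sigma)$.
\end{lemma}

\begin{proof}
To a solution $\ell$ assign the partition of $\{\pm1\}^m$ into level sets of $\ell\cdot\zeta$, together with the value of $\ell\cdot\zeta$ on each class for which $\sum p_\zeta\ne0$. These values are frequencies of $Q$, so there are finitely many possible assignments.

Suppose that two solutions $\ell$ and $\ell+v$, $v\ne0$, have the same assignment. Then $v\cdot\zeta$ is constant on each class and vanishes on the classes with $\sum p_\zeta\ne0$. Hence
\[
\sum_\zeta p_\zeta\er^{\ir\sigma\ell\cdot\zeta+sv\cdot\zeta}
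=\Tr\prod_{j=1}^m\begin{pmatrix}\er^{\ir\sigma\ell_j+sv_j}&0\\0&\er^{-\ir\sigma\ell_j-sv_j}\end{pmatrix}C_j,
\qquad C_j=\begin{pmatrix}1&c_j\\c_j&1\end{pmatrix},
\]
does not depend on $s$.

Consider the coefficient of $\exp(s\sum|v_j|)$. It is a product with one factor for each pair $i,i'$ of cyclically consecutive indices in the support of $v$. This factor is an entry of the matrix
\[
C_iE_{i+1}C_{i+1}\cdots E_{i'-1}C_{i'-1},\qquad E_j=\operatorname{diag}(\er^{\ir\sigma\ell_j},\er^{-\ir\sigma\ell_j}).
\]
The top frequency of any such entry comes from a single term, with coefficient $1$, $c_i$, $c_{i'-1}$ or $c_ic_{i'-1}$. So every factor is a non-zero exponential polynomial in $\sigma$, and the product is not identically zero. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}
Consider all convex polygons with a given spectrum.

\smallskip
\noindent\emph{The number of vertices.} If one of them has an obtuse angle, then by Corollary \ref{cor:inv} they all have the same largest angle $\alpha_*$. The exterior angles add up to $2\pi$, so $n\le2\pi/(\pi-\alpha_*)$. If there is no obtuse angle, then $n\le4$.

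\smallskip
\noindent\emph{The angles.} Since $\Phi\ge0$ and $\Phi(a)\to\infty$ as $a\to0$, the invariant $\Phi_P$ gives an upper bound $\mu_j\le C$. Let $\mathcal E$ be the set of exponents which occur with a non-zero coefficient in the expansion of $\mathcal R$. It is determined by the spectrum and has finitely many elements in $[0,2C]$.

Suppose that $2\mu_j$ is neither an integer nor composite. By \eqref{eq:rem} and Lemma \ref{lem:g}, the coefficient of $\lambda^{-2\mu_j}$ is then $B_{\mu_j}\sum_{\mu_i=\mu_j}g_i\ne0$. On the other hand, a composite representation of $2\mu_j$ can involve only $\mu_i<\mu_j$. So in all cases
\[
2\mu_j\in\mathcal E\cup\Big(\N_0+\sum_{i:\ \mu_i<\mu_j}2\mu_i\N_0\Big).
\]
Going through the $\mu_j$ in increasing order, we find finitely many possibilities for each. Hence there are finitely many possible sequences of angles. We fix one of them.

\smallskip
\noindent\emph{The sides.} A triangle is determined by its angles and perimeter, so let $n\ge4$. The exterior angle at an odd vertex is at least $2\pi/3$, so there are at most two odd vertices. The other vertices cut $\partial P$ into arcs. Since $c_j=0$ at odd vertices, $Q_P$ has the form considered in Lemma \ref{lem:lengths}, with the lengths of these arcs in place of $\ell$. By Theorem \ref{thm:KLPPS} and that lemma, there are finitely many possibilities for the arc lengths. We fix them as well.

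If there are no odd vertices, we are done. Otherwise the side length vectors with the given arc lengths lie in an affine space whose dimension is the number of odd vertices. Transferring length between the two sides adjacent to an odd vertex $j$ changes $\sum\ell_i\mathbf t_i$ by a multiple of $\mathbf t_j-\mathbf t_{j+1}\ne0$. So the closing condition $\sum\ell_i\mathbf t_i=0$ leaves a convex set of dimension at most one.

A convex polygon with $n\ge4$ which is not a rectangle has an obtuse angle, so $g_*$ is defined. It is a spectral invariant, and by Lemma \ref{lem:g} it takes each value at most twice on a segment. This completes the proof. \qed

\section{Triangles and other special polygons}\label{sec:tri}
In this section angles are measured in units of $\pi$. If $\varepsilon_j=1-\alpha_j/\pi$ are the exterior angles, then $\sum\varepsilon_j=2$ and $\Phi_P=\sum\Phi(1-\varepsilon_j)$. The function $\varepsilon\mapsto\Phi(1-\varepsilon)$ is strictly convex and vanishes at $0$. By Karamata's inequality, such a sum strictly increases when $(\varepsilon_j)$, padded with zeros if necessary, is replaced by a vector which majorises it and is not a rearrangement of it.

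\subsection{An inequality for $\Phi$}

\begin{lemma}\label{lem:Phi}
If $0<\varepsilon\le2/5$, then $\Phi(2\varepsilon/5)+\Phi(3\varepsilon/2)+\Phi(1-\varepsilon)<2\Phi(\varepsilon/2)$.
\end{lemma}

\begin{proof}
Let $M=\int_0^\infty u^{-2}\tanh^2u\dr u$. Since $\tanh^2u\ge u^2/(1+u^2)$, we have $M\ge\pi/2$. Further,
\[
0\le M-aI(a)=\int_0^\infty\tanh^2u\,\Big(\frac1{u^2}-\frac{a^2}{\sinh^2au}\Big)\dr u\le a\int_0^\infty\Big(\frac1{x^2}-\frac1{\sinh^2x}\Big)\dr x=a .
\]
Hence $M-2a\le-4a^2\Phi'(a)\le M$. Integrating, we get
\begin{gather*}
4\big(\Phi(\varepsilon/2)-\Phi(3\varepsilon/2)\big)\ge\frac{4M}{3\varepsilon}-2\log3,\qquad
4\big(\Phi(2\varepsilon/5)-\Phi(\varepsilon/2)\big)\le\frac M{2\varepsilon},\\
4\Phi(1-\varepsilon)\le\frac{M\varepsilon}{1-\varepsilon}\le\frac{4M}{15\varepsilon}.
\end{gather*}
The first quantity exceeds the sum of the other two by at least
\[
\frac{17M}{30\varepsilon}-2\log3\ge\frac{17\pi}{24}-2\log3>2.22-2.20>0.\qedhere
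\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:triangle}}
Let a convex polygon $P$ be isospectral to a triangle $\mathcal T$. They have the same perimeter $L$, and $\Phi_P=\Phi_{\mathcal T}$.

\smallskip
\noindent\emph{Case 1: all $\mu_j$ of $\mathcal T$ are integers.} By Corollary \ref{cor:inv} the same holds for $P$. The only possible sets of angles are
\[
(\tfrac12,\tfrac12,\tfrac12,\tfrac12),\qquad(\tfrac13,\tfrac13,\tfrac13),\qquad(\tfrac12,\tfrac14,\tfrac14),\qquad(\tfrac12,\tfrac13,\tfrac16).
\]
The corresponding vectors of exterior angles are strictly increasing in the majorisation order, so $\Phi_P$ distinguishes them. Thus $P$ is congruent to $\mathcal T$.

\smallskip
In the remaining cases $P$ and $\mathcal T$ have the common angle $1/\mu_*$.

\smallskip
\noindent\emph{Case 2: $P$ is a triangle.} The other two angles of $P$ and of $\mathcal T$ have the same sum and the same sum of values of $\Phi$. By strict convexity they coincide, so the triangles are congruent.

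\smallskip
\noindent\emph{Case 3: $P$ has $n\ge4$ vertices.} We show that this is impossible. As $P$ is not a rectangle, it has an obtuse angle. So $P$ and $\mathcal T$ have the same largest angle $1-\varepsilon$, with $\varepsilon<1/2$, and all exterior angles of $P$ are at least $\varepsilon$. Let the other angles of $\mathcal T$ be $t\le\varepsilon/2$ and $\varepsilon-t$. Let $t'$ be the smallest angle of $P$, attained at a vertex $A$.

We first show that
\begin{equation}\label{eq:tprime}
t'<t,\qquad \varepsilon<\tfrac25,\qquad t'<\tfrac25\varepsilon .
\end{equation}
The two largest exterior angles of $P$ add up to at most $2-2\varepsilon$. If $t'\ge t$, the exterior angles of $P$ are therefore strictly majorised by $(1-t,1-\varepsilon+t,\varepsilon,0,\dots,0)$, which gives $\Phi_P<\Phi_{\mathcal T}$. So $t'<t\le\varepsilon/2$.

The exterior angles at the $n-1\ge3$ vertices other than $A$ add up to $1+t'$. Hence $3\varepsilon\le1+t'$, and $\varepsilon<2/5$. These exterior angles are majorised by $(1+t'-2\varepsilon,\varepsilon,\varepsilon,0,\dots,0)$. Therefore
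\[
2\Phi(\varepsilon/2)+\Phi(1-\varepsilon)\le\Phi_{\mathcal T}=\Phi_P\le\Phi(t')+\Phi(2\varepsilon-t')+2\Phi(1-\varepsilon).
\]
Since $\Phi(2\varepsilon-t')\le\Phi(3\varepsilon/2)$, Lemma \ref{lem:Phi} gives $\Phi(t')>\Phi(2\varepsilon/5)$. This proves \eqref{eq:tprime}.

Call the union of the sides of $P$ not adjacent to $A$ the \emph{cap}, and let $d_P$ be its length. Each side of the cap makes an angle of at least $\varepsilon-t'/2$ with the bisector at $A$, and all these sides cross its direction in the same sense. Projecting $\partial P$ onto the line orthogonal to the bisector, we get
\[
\frac{d_P}{L-d_P}\le q(t'),\qquad\text{where}\quad q(x)=\frac{\sin(\pi x/2)}{\sin(\pi(\varepsilon-x/2))}.
\]
For the shortest side $d_{\mathcal T}$ of $\mathcal T$, the same projection gives $d_{\mathcal T}/(L-d_{\mathcal T})=q(t)$. The function $q$ is increasing on $(0,\varepsilon)$, so $d_P<d_{\mathcal T}$. Moreover, with $y=\pi\varepsilon/5<\pi/12$,
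\[
q(t')<\frac{\sin y}{\sin4y}=\frac1{4\cos y\cos2y}<\frac13 .
\]
Hence $d_P<L/4$. Each side of $P$ is shorter than $L/2$, so both sides adjacent to $A$ are longer than $L/2-d_P>d_P$.

At most one vertex of the cap is odd, because $1+t'<4/3$. So the cap has at least two vertices which are not odd. Let $B$ and $C$ be the first and the last of them, and let $d\in(0,d_P]$ be the length of the part of the cap between them.

The coefficient of $\er^{\ir\sigma(L-2d)}$ in $Q_P$ is the sum of $p_\zeta$ over those $\zeta$ for which the sides with $\zeta_i=-1$ have total length $d$. All such sides belong to the cap. If $p_\zeta\ne0$, the signs change only at vertices which are not odd, so these sides lie between $B$ and $C$. They must then fill the whole arc from $B$ to $C$. Thus the coefficient equals $c_Bc_C\ne0$.

We have found a frequency $L-2d\in(L-2d_{\mathcal T},L)$ of $Q_P$. But $Q_{\mathcal T}$ has no frequency in this interval, which contradicts Theorem \ref{thm:KLPPS}. \qed

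\subsection{Proof of Proposition \ref{prop:regular}}
Let $P$ be isospectral to a regular $m$-gon, $m\ge5$. By Corollary \ref{cor:inv}, all exterior angles of $P$ are at least $2/m$. The function $\Phi(1-\varepsilon)/\varepsilon$ is strictly increasing, so the equality $\Phi_P=m\Phi(1-2/m)$ forces them all to equal $2/m$. On equiangular $m$-gons, $g_*=\sum_jg_j$ is strictly convex and invariant under cyclic shifts of $\ell$. Averaging over these shifts shows that the regular polygon is its only minimiser with the given perimeter. Hence $P$ is regular.

The equilateral triangle is covered by Theorem \ref{thm:triangle}. By Case 1 above, a convex polygon isospectral to a rectangle is a rectangle. For rectangles all $p_\zeta$ equal $1$, so the two highest frequencies of $Q_P$ give the perimeter and the shorter side, as in the result of \cite{GLPS}.

Finally, two isospectral non-rectangular parallelograms have the same angles and perimeter. If adjacent sides have lengths $L/4\pm s$, then $g_*$ is an even, strictly convex function of $s$. So it determines $|s|$. \qed

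\appendix
\section{Proof of Theorem \ref{thm:model}}\label{app:model}
The Mellin transform reduces a sloping beach problem to a first order difference equation, cf.\ \cite{Eh}. The functions $V_\pm$ below play the role of the auxiliary function of Peters used in \cite[Appendix A]{LPPS1}.

\subsection{The difference equation}
Let $0<\alpha\le\pi$ and set
\[
\Theta_+(z,\theta)=\frac{\cos z\theta}{\cos(\alpha z/2)},\quad
\Theta_-(z,\theta)=\frac{\sin z\theta}{\sin(\alpha z/2)},\quad
\omega_+(z)=-z\tan\frac{\alpha z}2,\quad \omega_-(z)=z\cot\frac{\alpha z}2 .
\]
The function $r^z\Theta_\pm$ is harmonic. On $\theta=\alpha/2$ it equals $r^z$, and its normal derivative is $\omega_\pm(z)r^{z-1}$. The poles of $\Theta_+$ and $\omega_+$ are the odd multiples of $\mu$. Those of $\Theta_-$ and $\omega_-$ are the non-zero even multiples.

For $-2<\Re z<1$ define
\begin{gather*}
\tau(z)=\int_0^\infty\Big(\tanh\frac{\mu y}2-\tanh\frac y2\Big)\frac{\sinh((z+\frac12)y)}{2y\sinh(y/2)}\dr y,\qquad V_\pm=V^0_\pm\,\er^{\pm\tau},\\
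V_+^0(z)=2^{-z-\frac12}\frac{\Gamma(-\frac z2)}{\Gamma(\frac{1+z}2)},\qquad
V_-^0(z)=2^{-z-\frac12}\frac{\Gamma(\frac{1-z}2)}{\Gamma(1+\frac z2)} .
\end{gather*}
On each vertical line $\tau'$ is the Fourier transform of a Schwartz function. So in closed substrips $\tau'$ decays rapidly and $\tau$ is bounded, locally uniformly in $\mu\ge1$.

The classical integral $\int_0^\infty y^{-1}\tanh(\beta y)\cos(\xi y)\dr y=\log\coth(\pi\xi/4\beta)$ gives
\[
\er^{\tau(z-1)-\tau(z)}=\frac{\tan(\alpha z/2)}{\tan(\pi z/2)}.
\]
Together with Euler's reflection formula, this yields
\begin{equation}\label{eq:V}
V_\pm(z-1)=\omega_\pm(z)V_\pm(z),\qquad V_\pm(z)V_\pm(-1-z)=1 .
\end{equation}
Hence $V_\pm$ extend meromorphically to $\mathbb C$, with polynomial growth in vertical strips away from the real axis. They are holomorphic for $-2<\Re z<1$, except for a simple pole of $V_+$ at $0$, and they have no zeros for $-1<\Re z<0$. Their poles in $\Re z<0$ have the form $z_0-m$, where $m\in\N$ and $z_0$ is a negative pole of $\omega_\pm$. We omit the subscript $\pm$ when no confusion can arise.

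\subsection{Proof of part (i)}
Let first $\mu\in\N$. The reflections in the sides of $S$ generate a dihedral group, and the polynomial $u_k$ is odd under each of its reflections. Let $\mathbf n_1,\dots,\mathbf n_\mu$ be the unit normals to the mirrors, pointing to the side containing $S$. As in the Bethe ansatz of \cite{GS}, put
\[
U_k=\prod_{i=1}^\mu(1+\mathbf n_i\cdot\nabla)\,u_k .
\]
The reflection in a side of $S$ with inward normal $\mathbf n$ permutes the other $\mathbf n_i$. So $U_k=(1+\mathbf n\cdot\nabla)v$ with $v$ odd under that reflection. On that side, $(1-\mathbf n\cdot\nabla)U_k=(1-(\mathbf n\cdot\nabla)^2)v=0$. The remaining assertions are clear in this case.

Now let $\mu\notin\N$, and choose the sign $\pm$ to be the parity of $u_k$. Let $\beta_0=k\mu-1>0$, and fix $c\in(-1,0)$ with $c\notin\beta_0+\mathbb Z$. For $\beta$ in a small punctured neighbourhood of $\beta_0$ set
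\[
w_\beta(r,\theta)=\frac1{2\pi\ir}\int_{\mathcal L}r^z\,\Theta(z,\theta)\frac{V(z)}{V(\beta)}\frac{\pi}{\sin\pi(z-\beta)}\dr z .
\]
Here $\mathcal L$ consists of the line $\Re z=c$, oriented upwards, and of small positively oriented circles around those points $\beta-m$, $m\in\N_0$, which lie to the right of this line. The integral converges exponentially with all derivatives. So $w_\beta$ is harmonic, and it is meromorphic in $\beta$.

On $\theta=\alpha/2$, by \eqref{eq:V}, $\partial_nw_\beta$ equals minus the same integral taken over $\mathcal L-1$. As $V$ is holomorphic for $-2<\Re z<0$, the two integrals differ only by the residue at $z=\beta$. Thus
\[
\partial_nw_\beta+w_\beta=r^\beta\qquad\text{on }\theta=\alpha/2 .
\]
Let $w$ be the constant term of the Laurent expansion of $w_\beta$ at $\beta_0$. Since $\partial_nu_k=-k\mu r^{\beta_0}$ on $\theta=\alpha/2$, the function
\[
U_k=u_k+k\mu\,w
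\]
solves \eqref{eq:beach}.

Move the line to $\Re z=\epsilon$, with $\epsilon>0$ small. The residues at the points $\beta-m$ which are crossed cancel the corresponding circles, and the pole at $0$ contributes a constant. So $U_k=\mathrm{const}+O(r^\epsilon)$ as $r\to0$, and this estimate can be differentiated.

Moving the line to the left gives the expansion as $r\to\infty$. There are two kinds of poles.

The poles of $\Theta V$ lie at the points $-l\mu-m$, with $l\ge1$, $l\equiv k\pmod2$ and $m\in\N_0$. They give terms $r^{k\mu-\nu}(\log r)^p$ with $\nu\in2\mu\N+\N_0$.

The pole at $\beta-m$ gives
\[
(-1)^m\omega(\beta)\omega(\beta-1)\cdots\omega(\beta-m+1)\,\Theta(\beta-m,\theta)\,r^{\beta-m}.
\]
At $\beta_0$ this produces the power $r^{k\mu-m-1}$. Logarithms appear only if the coefficient has a pole at $\beta_0$. This requires $i+1\in2\mu\N$ for some $0\le i\le m$, and then $m+1\in2\mu\N+\N_0$. So all terms belong to $r^{k\mu}(\M\setminus\{1\})$, which proves (i).

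\subsection{Proof of part (ii)}
Let $k=1$ and $\mu\notin\N$. The function $\omega_+$ is finite and non-zero on $(0,\mu)$. By \eqref{eq:V}, $V_+(\mu-1)$ is therefore finite and non-zero, and so is $V_+(-\mu)=1/V_+(\mu-1)$. In particular, $w_\beta$ is regular at $\beta_0=\mu-1$.

The poles of the integrand which contribute before $z=-\mu$ are simple and lie in $\mu-\N$. Near $z=-\mu$ we have $\cos(\alpha z/2)\sim\frac\alpha2(z+\mu)$. So the residue at $-\mu$ contributes to $U_1$ the term
\begin{align*}
&B_\mu r^{-\mu}\cos\mu\theta,&B_\mu&=\frac{2\mu^2V_+(-\mu)^2}{\sin2\pi\mu},&&\text{if }2\mu\notin\N,\\
&r^{-\mu}\big(B_\mu\log r\cos\mu\theta+b(\theta)\big),&B_\mu&=\frac{2\mu^2V_+(-\mu)^2}{\pi},&&\text{if $2\mu$ is odd},
\end{align*}
with a smooth function $b(\theta)$. In both cases $B_\mu\ne0$.

The harmonic function $Z=r\partial_rU_1$ satisfies $\partial_nZ+Z=-U_1$ on $\partial S$. Green's formula, to which the vertex does not contribute, gives
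\[
\int_{\partial S\cap\{r<R\}}U_1^2\dr s=\int_{-\alpha/2}^{\alpha/2}\Big(U_1\,(r\partial_r)^2U_1-(r\partial_rU_1)^2\Big)\Big|_{r=R}\dr\theta .
\]
If $2\mu\notin\N$, the only pair of exponents of $U_1$ with sum zero is $(\mu,-\mu)$. It contributes $4\mu^2B_\mu\int\cos^2\mu\theta\dr\theta=2\pi\mu B_\mu$. If $2\mu$ is odd, this pair contributes $2\pi\mu B_\mu\log R+\mathrm{const}$, and the other pairs with sum zero contain no logarithms. This proves (ii).

\subsection{Proof of part (iii)}
Write $\hat\eta(z)=\int_0^\infty\eta(r)r^{-z-1}\dr r$, and let $\eta\in C_c^\infty(0,\infty)$. The function $\hat\eta/V$ is holomorphic and rapidly decreasing in $|\Re z|<1$. Let $\eta_1$ be its inverse transform, and let $\eta_2=r\eta_1/(1+r)$. Then $\hat\eta_2$ is holomorphic and rapidly decreasing in $-1<\Re z<2$, and
\[
\hat\eta_2(z)+\hat\eta_2(z+1)=\hat\eta(z)/V(z).
\]
Set
\[
u=\frac1{2\pi\ir}\int_{\Re z=-1/2}r^z\,\Theta(z,\theta)V(z)\hat\eta_2(z)\dr z .
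\]
Moving the contour to $\Re z=1/2$ and using \eqref{eq:V}, we find that $\partial_nu+u=\eta$ on $\theta=\alpha/2$, and that $u=\mathrm{const}+O(r^{1/2})$ at the vertex. Also $u|_{\partial S}\in L^2$ and $\nabla u\in L^2(S)$. So $u$ is the weak solution with the even or odd extension of $\eta$ as boundary data.

Since $r/(1+r)=\frac1{2\pi\ir}\int_{\Re s=1/4}r^s\frac{\pi}{\sin\pi s}\dr s$, the map $\eta\mapsto u|_{\theta=\alpha/2}$ has the distributional kernel
\[
G_\pm(r,r')=\frac1{(2\pi\ir)^2}\int_{\Re z=-1/4}\int_{\Re w=-1/2}r^zr'^{\,w}\,\frac{\pi V_\pm(z)V_\pm(w)}{\sin\pi(z+w+1)}\dr w\dr z .
\]
For two points on the same side, $G^S_1=\frac12(G_++G_-)$. The half-plane corresponds to $\alpha=\pi$, that is, to $\tau=0$. So $2(G_1^S-G_1^H)$ is given by the same integral with $V_\pm(z)V_\pm(w)$ replaced by
\[
E(z,w)=\sum_\pm V^0_\pm(z)V^0_\pm(w)\big(\er^{\pm(\tau(z)+\tau(w))}-1\big).
\]
Let $s=z+w+1$. For every $N$,
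\[
\tau(z)+\tau(w)=\tau(z)-\tau(z-s)=O\big((1+|s|)^{N+1}(1+|z|)^{-N}\big).
\]
The integral therefore converges absolutely, and we may set $r'=r$:
\[
h_\alpha(r)=\frac1{2\pi\ir}\int_{\Re s=1/4}r^{s-1}\frac{\pi Y(s)}{\sin\pi s}\dr s,\qquad
Y(s)=\frac1{2\pi}\int_{\mathbb R}E\Big(\frac{s-1}2+\ir\xi,\frac{s-1}2-\ir\xi\Big)\dr\xi .
\]
The function $Y$ is holomorphic in $|\Re s|<1$, with polynomial growth in closed substrips.

To expand $Y$ at $s=0$, let $\vartheta(\xi)=\tau'(-\frac12+\ir\xi)$ and $\psi_\pm(\xi)=(\log V^0_\pm)'(-\frac12+\ir\xi)$. The functions $\tau$ and $\log V_\pm^0$ are odd about $z=-\frac12$. Hence the integrand of $Y$ equals
\[
\sum_\pm\er^{s\psi_\pm}(\er^{\pm s\vartheta}-1)+O(s^3)=s^2\big(\vartheta^2+\vartheta(\psi_+-\psi_-)\big)+O(s^3).
\]
Since $V_+^0/V_-^0=-\cot(\pi z/2)$, we have $\psi_+-\psi_-=2\vartheta_0$, where $\vartheta_0=\pi/(2\cosh\pi\xi)$. The coefficient of $s^2$ is thus $(\vartheta+\vartheta_0)^2-\vartheta_0^2$. Moreover,
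\[
\vartheta_0(\xi)=\int_0^\infty\frac{\tanh(y/2)}{2\sinh(y/2)}\cos\xi y\dr y,\qquad
(\vartheta+\vartheta_0)(\xi)=\int_0^\infty\frac{\tanh(\mu y/2)}{2\sinh(y/2)}\cos\xi y\dr y .
\]
By Parseval's identity,
\[
Y(s)=\tfrac14(I(a)-1)s^2+O(s^3).
\]
So $\pi Y(s)/\sin\pi s$ is holomorphic in $|\Re s|<1$. Moving the contour to $\Re s=\pm\frac12$ gives the bound on $h_\alpha$. By Mellin inversion,
\[
\int_0^\infty r^{-s}h_\alpha(r)\dr r=\frac{\pi Y(s)}{\sin\pi s}=\tfrac14(I(a)-1)s+O(s^2).
\]
The value and the derivative at $s=0$ give the two integrals in (iii). \qed

\section{A numerical example}\label{app:square}
This check is not used in the proofs. The non-zero eigenvalues of the square $(-1,1)^2$ are known explicitly \cite{GP}. They begin with
\[
0.688,\ 0.688,\ 1,\ 2.324,\ 2.324,\ 2.390,\ 2.390,
\]
and continue in quadruples exponentially close to $(2m+1)\pi/4$, $m\ge2$. The disk of the same perimeter has the double eigenvalues $\pi m/4$, $m\in\N$, which we list as $\sigma_1^\circ\le\sigma_2^\circ\le\dots$. Using Wallis' product for the tail, we find
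\[
\prod_{k\ge1}\frac{\sigma_k}{\sigma_k^\circ}\approx0.489\cdot1.126\cdot\frac{32}{9\pi}\approx0.623\approx\er^{-0.47}.
\]
This agrees with \eqref{eq:det}, since $\Phi_P=4\Phi(1/2)\approx0.47$.

\end{document}
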